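\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ione}{\mathfrak{i}_1}
\newcommand{\eps}{\varepsilon}
\newcommand{\rat}{\dashrightarrow}
\numberwithin{equation}{section}

\begin{document}

\title{Unboundedness of Rational Maps between Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the existence of a rational map between smooth quadrics of given dimensions cannot, in general, be described by finitely many algebraic criteria. Over one rational function field over $\mathbb{C}$, we construct a quadric surface and quadrics of dimension $38$ to which it maps, but only by forms of arbitrarily large degree. This persists over extensions of odd degree, and it cannot happen for a conic. We also construct birational quadrics of a fixed dimension with the same unboundedness property. Thus birational equivalence, stable birational equivalence and the first Witt index are not first-order in the coefficients. Along the way, we prove Totaro's ruledness conjecture for a new class of quadrics. The lower bounds come from degenerating smooth quadrics to quasilinear ones.
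\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the theory of quadratic forms is to decide when one anisotropic quadric admits a rational map to another. The known results are of two kinds. Those of the first kind are numerical obstructions which hold in every dimension. They began with D. Hoffmann's separation theorem \cite{Hof95} and include the following statement, in which $\ione$ denotes the first Witt index.

\begin{theorem}[\cite{KM03}, Theorem 4.1]
Let $X \rat Y$ be a rational map of anisotropic quadrics in characteristic different from $2$. Then $\dim X-\ione(X)\leq \dim Y-\ione(Y)$, with equality exactly when there is also a rational map $Y\rat X$.
\end{theorem}

Those of the second kind are exact criteria, obtained one dimension at a time. For example, an anisotropic form of dimension at most $10$ with $\ione>1$ is a Pfister neighbour or a multiple of a binary form (see \cite{Tot07}, \S3). O. Izhboldin gave explicit descriptions of rational maps and stable birational equivalences in many small dimensions (\cite{Izh04}, \cite{Kar04}). Descriptions of this sort underlie the low-dimensional cases of two open problems (see \cite{Tot09}). The \emph{quadratic Zariski problem} asks whether stably birational quadrics of equal dimension are birational. B. Totaro's \emph{ruledness conjecture} predicts that an anisotropic quadric with $\ione>1$ is ruled.

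For quasilinear quadrics, which are defined by diagonal forms in characteristic $2$, Totaro settled both problems in all dimensions \cite{Tot08}. S. Scully extended much of this theory to quasilinear hypersurfaces of prime degree \cite{Scu13}. In that setting the isotropic vectors form a linear subspace, so rational maps can be found by linear algebra.

Our purpose is to show that, for smooth quadrics, finite lists of criteria do not exist in general. Given quadrics $X$ and $Y$, let $\delta(X,Y)$ be the least $e$ such that some rational map $X\rat Y$ is given by forms of degree $e$, and put $\delta(X,Y)=\infty$ if there is no such map. By compactness, any finite list of algebraic criteria would bound the finite values of $\delta(X,Y)$ in terms of $\dim X$ and $\dim Y$. Such a bound exists when $X$ is a conic (Proposition \ref{conic}). It fails for surfaces. Let $k$ be any algebraically closed field of characteristic $0$.

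\begin{theorem}\label{mainA}
Let $F$ be the field of rational functions in $20$ variables over $k$. There are an anisotropic quadric surface $X$ and anisotropic quadrics $Y_1,Y_2,\dots$ of dimension $38$ over $F$ such that:
\begin{enumerate}
\item For every $m$, there is a rational map $X\rat Y_m$.
\item For any finite extensions $L_m/F$ of odd degree, $\delta(X_{L_m},(Y_m)_{L_m})\to\infty$.
\end{enumerate}
\end{theorem}

The maps in this theorem come from isogenies of elliptic curves. Rational maps between quadrics of equal dimension are far more constrained, but they too are unbounded.

\begin{theorem}\label{mainB}
Let $d>2^{42}$ with $d\equiv1 \bmod 4$. For every $N$, there are a finitely generated extension of $k$ and birational anisotropic quadrics $X$, $Y$ of dimension $d$ over it such that $\delta(X,Y)>N$.
\end{theorem}

We have not tried to minimise the dimensions. Call a property of quadrics of given dimensions \emph{first-order} if a single formula in the language of rings, with parameters in $k$, expresses it in terms of the coefficients over all fields containing $k$. Membership in one of finitely many algebraic families of normal forms is such a property.

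\begin{corollary}\label{logic}
Let $d$ be as in Theorem \ref{mainB}. None of the following is first-order:
\begin{enumerate}
\item The existence of a rational map from a smooth quadric surface to a smooth quadric of dimension $38$.
\item Birationality, or stable birationality, of two smooth quadrics of dimension $d$.
\item The inequality $\ione>1$, or ruledness, for anisotropic quadrics of dimension $d+1$.
\end{enumerate}
Moreover, \textup{(1)} is not equivalent to the validity of a first-order condition over some extension of odd degree.
\end{corollary}

The birational maps needed for Theorem \ref{mainB} come from a new construction, which also gives the following case of the ruledness conjecture.

\begin{theorem}\label{mainC}
Let $\nu,\pi_1,\dots,\pi_r$ be anisotropic Pfister forms over a field $F$ of characteristic $0$, with $\dim\nu=4$ and $r\geq1$. Let $Z$ be the quadric of $\nu\perp t_1\pi_1\perp\dots\perp t_r\pi_r$ over $F(t_1,\dots,t_r)$. The following are equivalent:
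\begin{enumerate}
\item $\ione(Z)>1$.
\item $Z$ is ruled.
\item Some extension of $F$ of degree $\equiv2 \bmod 4$ splits all of $\nu,\pi_1,\dots,\pi_r$.
\end{enumerate}
\end{theorem}

If the extension in (3) is quadratic, then ruledness is due to M. Knebusch and to H. Ahmad and J. Ohm (\cite{AO95}; see \cite{Tot07}, Lemma 3.2). We do not settle the quadratic Zariski problem or the ruledness conjecture in general. What Theorem \ref{mainB} shows is that a positive solution of the former cannot consist of finitely many formulas in each dimension.

The lower bounds rest on the rigidity of quasilinear forms studied in \cite{Hof04} and \cite{Scu13}. We perturb a form which is quasilinear modulo a valuation above $2$. The reduction of an isotropic vector is then confined to a linear subspace, on which the perturbation imposes an \emph{arbitrary} quadratic equation. This allows us to import two kinds of unboundedness known in other contexts. The first concerns zeros of forms with coefficients polynomial in two variables. It was found by A. Prestel over $\mathbb{R}$ \cite{Pre87}, and it also appears in the quadric bundles of B. Hassett, A. Pirutka and Y. Tschinkel \cite{HPT18}. The second is C. Voisin's theorem that the least odd degree of a point on a quartic threefold is unbounded \cite{Voi25}. These results concern equations with variable coefficients, or varieties other than quadrics.

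After some preliminaries in \S2, we set up the degeneration in \S3 and prove Theorem \ref{mainA} in \S4. Pfister forms are treated in \S5, and the remaining results are proved in \S6.\\

We write $X_q$ for the projective quadric of a form $q$, and $D(q)$ for its set of nonzero values. A Pfister form is a nonempty tensor product of forms $\form{1,a}$, and its pure part $\pi'$ is defined by $\pi\simeq\form{1}\perp\pi'$. We use the following standard facts in characteristic $0$ (see \cite{EKM08}). Anisotropic forms stay anisotropic over extensions of odd degree. An isotropic Pfister form is hyperbolic (we say \emph{split}), and the nonzero values of a Pfister form are similarity factors. An anisotropic Pfister form $\pi$ is split by $F(\sqrt{-b})$ if and only if $b\in D(\pi')$. If $\sigma$ becomes hyperbolic over a finite extension $M/F$, then all norms from $M^*$ are similarity factors of $\sigma$. If $X\rat Y$ is a rational map of smooth quadrics, then $Y$ has a point over every field over which $X$ has one.

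\section{Specialisation and ultraproducts}

This section collects some elementary tools. Valuations may have any rank. A bar denotes reduction, and $\OO$ is the valuation ring.

\begin{lemma}\label{prolong}
Let $L/F$ be a finite separable extension whose degree is not divisible by $n$. Every valuation of $F$ has a prolongation to $L$ whose ramification index $e$ and residue degree $f$ satisfy $n\nmid ef$.
\end{lemma}
\begin{proof}
Over the henselisation of $F$, the algebra $L$ becomes a product of fields, one for each prolongation. One factor has degree not divisible by $n$, and $ef$ divides that degree by Ostrowski's lemma.
\end{proof}

We say that an extension $F'$ of $F$ \emph{specialises to $F$} if it has a valuation which is trivial on $F$ and has residue field $F$. This holds for the function field of a variety with a smooth rational point, and the valuation can be centred at that point. Lemma \ref{prolong} has the following consequence in this situation. If a projective $F$-scheme has a point over a separable extension $L/F'$ of degree not divisible by $n$, then it has a point over an extension of $F$ whose degree is at most $[L:F']$ and is not divisible by $n$.

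Elements $t_1,\dots,t_r$ of a valued field are called \emph{independent} if their values are linearly independent in the value group modulo $2$.

\begin{lemma}\label{ramify}
Let $t_1,\dots,t_r$ be independent in a valued field $K$. Give $K(c)$ the Gauss valuation, where $c$ is a finite set of variables, and let $u_1,\dots,u_r$ be units of $K(c)$. Then $K(c)(\sqrt{u_1t_1},\dots,\sqrt{u_rt_r})$ has residue field $\bar K(c)$.
\end{lemma}
\begin{proof}
The degree over $K(c)$ is at most $2^r$, and the ramification index is at least $2^r$.
\end{proof}

The last assertion below is due to J.-L. Colliot-Th\'el\`ene and M. Levine \cite{CTL10}.

\begin{lemma}\label{generic}
Let $\Lambda\neq0$ be a space of quadratic forms on $\PP^n_F$, with base locus $B$, over any field $F$. Let $W$ be the intersection of $r\leq n$ independent generic members, over $K=F(\Lambda^r)$. Then $\CH_0(W\setminus B_K)$ is generated by $h^{n-r}$, where $h$ is the hyperplane class. In particular, if the generic member of $\Lambda$ is isotropic, then $B$ has a closed point of odd degree.
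\end{lemma}
\begin{proof}
The incidence variety in $(\PP^n\setminus B)\times\Lambda^r$ is a vector bundle over $\PP^n\setminus B$. Its Chow groups are therefore generated by powers of $h$, and they surject onto those of its generic fibre over $\Lambda^r$. For $r=1$, it follows that $\CH_0(W)$ is generated by the points of $B_K$ and a class of degree $2$. If $W(K)\neq\emptyset$, then $B_K$ has a zero-cycle of odd degree. So does $B$, since $K/F$ is purely transcendental.
\end{proof}

All ultraproducts will be taken with respect to a non-principal ultrafilter. By \L o\'s's theorem, a first-order condition holds in an ultraproduct if and only if it holds in almost all factors. Valuations pass to ultraproducts, together with their value groups and residue fields.

\begin{lemma}\label{ultra}
Let $X_m$, $Y_m$ be smooth quadrics of fixed positive dimensions over fields $F_m$, and let $X$, $Y$ be the resulting quadrics over the ultraproduct. Then $\delta(X,Y)\leq e$ if and only if $\delta(X_m,Y_m)\leq e$ for almost all $m$.
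\end{lemma}
\begin{proof}
The inequality $\delta(X_p,X_q)\leq e$ says that $p$ divides $q(g)$ for some tuple $g$ of forms of degree $e$, not all divisible by $p$. This is a first-order condition.
\end{proof}

\begin{proposition}\label{conic}
If $X$ is a smooth conic and $Y$ a smooth quadric of positive dimension in characteristic $0$, then $\delta(X,Y)$ is either infinite or bounded in terms of $\dim Y$.
\end{proposition}
\begin{proof}
Write $Y=X_q$ and $X=X_{\nu'}$, with $\nu$ a $2$-fold Pfister form. The function field of a conic is excellent by a theorem of J. Arason (see \cite{Ros90}), and an anisotropic form which it splits is a multiple of $\nu$. Hence there is a map $X\rat Y$ if and only if $q$ is Witt equivalent to $q_1\perp(\nu\otimes q_2)$ for some forms with $\dim q_1=\dim q-2$ and $\dim q_2\leq\dim q$. This condition is first-order. An ultraproduct of pairs with finite $\delta$ tending to infinity would therefore have finite $\delta$, contrary to Lemma \ref{ultra}.
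\end{proof}

\section{Quadratic forms with quasilinear reduction}

We now explain how to build a prescribed equation into a pair of quadrics. Elements $a_1,\dots,a_n$ of a field $\kappa$ of characteristic $2$ are \emph{$2$-independent} if $[\kappa^2(a_1,\dots,a_n):\kappa^2]=2^n$.

\begin{definition}
A \emph{dyadic field} is a valued field $(F,v)$ of characteristic $0$, together with an element $\eps$ such that
\[
0<v(\eps)<v(2)\qquad\text{and}\qquad v(\eps)\notin 2v(F^*).
\]
Units of $F$ are called $2$-independent if their residues are.
\end{definition}

These conditions are preserved by ultraproducts. They are also preserved by extensions of odd degree, provided that we prolong $v$ with $ef$ odd, as Lemma \ref{prolong} allows.

\begin{example}\label{dyadic}
Let $K$ be a valued field of characteristic $0$ with residue field $\kappa$ of characteristic $2$. On the rational function field $K(a_1,\dots,a_n,\eps)$, compose the Gauss valuation with the $\eps$-adic valuation of $\kappa(a_1,\dots,a_n,\eps)$. The result is a dyadic field with residue field $\kappa(a_1,\dots,a_n)$, in which the $a_j$ are $2$-independent.
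\end{example}

If a form $q$ over $\OO$ has anisotropic reduction, then
\begin{equation}\label{even}
v(q(y))=2\min_i v(y_i)
\end{equation}
for all vectors $y$. In particular, $q$ is anisotropic. All our lower bounds depend on the next observation.

\begin{lemma}\label{key}
Let $F$ be dyadic, and let $\varphi$ be a diagonal form on $\OO^N$. Suppose that $\OO^N=W\oplus W'$, where $\varphi|_W=0$ and $\varphi|_{W'}$ has anisotropic reduction. If $\varphi(y)=\eps c$ with $y\in\OO^N$ and $c\in\OO$, then $\bar y\in\bar W$ and $\bar c=0$.
\end{lemma}
\begin{proof}
Let $y'$ be the component of $y$ in $W'$. The polar form of $\varphi$ is divisible by $2$, so $\varphi(y')\equiv\eps c \bmod 2\OO$. This gives $\bar y'=0$. If $c$ were a unit, it would also give $v(\varphi(y'))=v(\eps)$, contradicting \eqref{even}.
\end{proof}

Applying this to $\psi\perp-\psi$, with $W$ the diagonal, we get:

\begin{corollary}\label{keytwo}
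Let $\psi$ be a diagonal form over $\OO$ with anisotropic reduction. If $\psi(y)-\psi(z)=\eps c$ with $y$, $z$ and $c$ integral, then $\bar y=\bar z$ and $\bar c=0$.
\end{corollary}

Let $F$ be dyadic. Let $Q(z_1,\dots,z_r)$ be any quadratic form whose coefficients are polynomials of degree at most $e$ in $\OO[c_1,\dots,c_d]$, where $d,e\geq1$. Below, $\mu$ and $\rho$ run over the monomials in $x_0,\dots,x_{d+1}$ of degrees $e-1$ and $e$ respectively, and $1\leq i\leq r$. Suppose that $F$ contains units $t_1,\dots,t_{d+1}$ and $a_{i,\mu}$ which together are $2$-independent. Put $t_0=1$, and let $X$ be the quadric $\sum_j t_jx_j^2=0$, of dimension $d$. We use affine coordinates with $x_0=1$, and embed $F(c_1,\dots,c_d)$ in $F(X)$ by $c_j=t_jx_j^2$.

In variables $y_{i,\rho}$, consider the diagonal form
\[
\varphi(y)=\sum_{i,\mu}a_{i,\mu}\sum_{j=0}^{d+1}t_j\,y_{i,\mu x_j}^2 .
\]
Over $F(X)$, it vanishes on all vectors $y(z)$ given by $y_{i,\rho}=z_i\rho(x)$. The coefficients of $Q$ have degree at most $2e$ in $x$, so we can choose a quadratic form $f(y)$ over $\OO$ with $f(y(z))=Q(z)$. Let $Y$ be the quadric defined over $F$ by $\varphi+\eps f$.

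\begin{proposition}\label{encode}
The quadrics $X$ and $Y$ are anisotropic. Moreover:
\begin{enumerate}
\item If $Q$ is isotropic over $F(c_1,\dots,c_d)$, then there is a rational map $X\rat Y$.
\item If there is a rational map $X\rat Y$, then $\bar Q$ is isotropic over the function field of the quasilinear quadric $\bar X$.
\end{enumerate}
\end{proposition}
\begin{proof}
The products $\bar a_{i,\mu}\bar t_j$ are linearly independent over $\bar F^2$, so both forms have anisotropic reduction. Part (1) follows from $(\varphi+\eps f)(y(z))=\eps Q(z)$.

For (2), give $F(x_1,\dots,x_d)$ the Gauss valuation. The residue of $x_{d+1}^2$ is not a square, so $F(X)$ is dyadic, with the same value group and with residue field $K=\bar F(\bar X)$. The field $K^2$ is quadratic over $K_0=\bar F^2(x_1^2,\dots,x_d^2)$, and
\[
K^2(\bar t_1,\dots,\bar t_d)=K_0(\bar t_1,\dots,\bar t_{d+1}).
\]
Counting degrees, we see that $\bar t_1,\dots,\bar t_d$ and the $\bar a_{i,\mu}$ are $2$-independent in $K$.

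Suppose that $\bar\varphi(y)=0$ for a vector $y$ over $K$. The $\bar a_{i,\mu}$ are linearly independent over the displayed field, so $\sum_j\bar t_jy_{i,\mu x_j}^2=0$ for all $i$ and $\mu$. The solutions of $\sum_j\bar t_ju_j^2=0$ form a subspace which meets the hyperplane $u_{d+1}=0$ trivially, so they are the multiples of $x$ (compare \cite{Scu13}, Example 5.2). Thus $y_{i,\mu x_j}=x_jy_{i,\mu x_0}$. By induction, $y=y(z)$ with $z_i=y_{i,x_0^e}$.

Lemma \ref{key} now applies over $F(X)$, with $W$ the module of integral vectors $y(z)$, and with $W'$ defined by $y_{i,x_0^e}=0$ for all $i$. A rational map $X\rat Y$ gives an integral vector $y$ with $\bar y\neq0$ and $\varphi(y)=-\eps f(y)$. Hence $\bar y=y(z)$ for some nonzero $z\in K^r$, and $\bar Q(z)=\bar f(\bar y)=0$.
\end{proof}

\section{Rational maps from a quadric surface}

To prove Theorem \ref{mainA}, we choose a form $Q$ whose zeros correspond to isogenies. Fix a valuation of $k$ extending the $2$-adic valuation of $\mathbb{Q}$, and let $\kappa$ be its residue field.

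Let $E_\lambda\subset\PP^1\times\PP^1$ be the curve of bidegree $(2,2)$ with equation
\[
(u^2+u)(w^2+w)=\lambda .
\]
The group $G=(\mathbb{Z}/2)^2$ acts on it by $u\mapsto-1-u$ and $w\mapsto-1-w$. In characteristic $2$, and for $\lambda\neq0$, the curve is smooth of genus one. It then contains no point fixed by $G$, since it does not contain $(\infty,\infty)$. The next lemma is an integral version of Jacobi's transformations of odd order.

\begin{lemma}\label{isogenies}
There are units $\lambda_0,\lambda_1,\dots$ of $k$ such that the curves $E_{\lambda_m}$ are integral, each receives a $G$-equivariant rational map from $E_{\lambda_0}$, and the reductions $E_{\bar\lambda_m}$ have distinct $j$-invariants.
\end{lemma}
\begin{proof}
Let $A$ be an elliptic curve over the valuation ring of $k$, with Weierstrass abscissa $\xi$. Let $P$ be a point of order $4$ whose reduction also has order $4$. Put
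\[
u(z)=\frac{\xi(P)-\xi(2P)}{\xi(z)-\xi(P)},\qquad w(z)=u(z-P).
\]
The numerator is a unit, so what follows holds on both fibres of $A$. The functions $u$ and $u+1$ have divisors $2(0)-(P)-(-P)$ and $2(2P)-(P)-(-P)$. Comparing divisors and values at $0$ gives $u(z+2P)=-1-u(z)$. Moreover, $(u^2+u)(w^2+w)$ has trivial divisor, so it is a constant unit $\lambda$. The involutions $z\mapsto2P-z$ and $z\mapsto-z$ act on $(u,w)$ as the two generators of $G$. Since $u$ generates the field of even functions and $w$ is not even, $(u,w)$ maps each fibre of $A$ birationally onto the corresponding fibre of $E_\lambda$.

Take $A$ with ordinary reduction, so that such a point $P$ exists, and call the resulting unit $\lambda_0$. For a subgroup $C$ of odd prime order $p$, apply the construction to $A/C$ and the image of $P$. The isogeny $A\to A/C$ is $G$-equivariant. There are $p+1$ choices for $C$, with distinct reductions. On the other hand, the homomorphisms between two fixed ordinary curves form a lattice of rank at most $2$, so only $O(\sqrt p)$ of them have degree $p$. As $p$ varies, the reductions of the curves $A/C$ therefore have infinitely many $j$-invariants.
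\end{proof}

Let $\Gamma_\lambda$ be the curve of bidegree $(2,2)$ over $k(c_1)$ given by
\begin{equation}\label{twist}
\bigl(c_1+(1+4c_1)(U^2+U)\bigr)\bigl(\lambda_0+(c_1+4\lambda_0)(W^2+W)\bigr)=\lambda c_1 .
\end{equation}
Write $u_0,w_0$ for the coordinates on $E_{\lambda_0}$, and identify $k(c_1)$ with $k(E_{\lambda_0})^G$ by $c_1=u_0^2+u_0$. The substitution
\[
u=u_0+(1+2u_0)U,\qquad w=w_0+(1+2w_0)W
\]
is an isomorphism from $\Gamma_\lambda$ to $E_\lambda$ over $k(E_{\lambda_0})$. Under it, the $k(c_1)$-points of $\Gamma_\lambda$ are exactly the $G$-equivariant rational maps $E_{\lambda_0}\rat E_\lambda$. The same holds in characteristic $2$.

In the Segre embedding, $\Gamma_\lambda$ is cut out by $z_1z_4-z_2z_3$ and a quadratic form $h_\lambda$ read off from \eqref{twist}. The coefficients of
\[
Q_\lambda=h_\lambda+c_2(z_1z_4-z_2z_3)
\]
lie in $\mathbb{Z}[\lambda_0,\lambda][c_1,c_2]$ and have degree at most $2$ in $(c_1,c_2)$.

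\begin{proof}[Proof of Theorem \ref{mainA}]
We use \S3 with $d=e=2$ and $r=4$. It requires three elements $t_j$, sixteen elements $a_{i,\mu}$, and $\eps$. Let these be the twenty variables of $F$, valued as in Example \ref{dyadic}. Then $X$ is the quadric of $\form{1,t_1,t_2,t_3}$. Let $Y_m$ be the quadric attached to $Q_{\lambda_m}$. There are forty variables $y_{i,\rho}$, so $\dim Y_m=38$. By Lemma \ref{isogenies}, $\Gamma_{\lambda_m}$ has a $k(c_1)$-point. Hence $Q_{\lambda_m}$ is isotropic, and Proposition \ref{encode} gives (1).

Suppose that (2) fails, and pass to a subsequence on which $\delta$ is bounded. Prolong $v$ to $L_m$ with $ef$ odd. The field $\bar F$ has a monomial valuation, trivial on $\kappa$, for which $t_1,t_2,t_3$ are independent. Prolong it to $\bar L_m$ with odd ramification index. The ultraproduct $L$ of the $L_m$ is then dyadic, and $\bar L$ carries a valuation for which $t_1,t_2,t_3$ are independent. This valuation is trivial on the ultrapower $\kappa_\infty$ of $\kappa$. Let $\kappa'\supset\kappa_\infty$ be its residue field, and let $\bar\lambda\in\kappa_\infty$ be the class of $(\bar\lambda_m)$.

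By Lemma \ref{ultra} and Proposition \ref{encode}, the form $Q_{\bar\lambda}$ is isotropic over
\[
\bar L(\bar X)=\bar L(c_1,c_2)\bigl(\sqrt{c_1t_1},\sqrt{c_2t_2},\sqrt{(1+c_1+c_2)t_3}\bigr).
\]
By Lemma \ref{ramify}, it is isotropic over $\kappa'(c_1,c_2)$. Lemma \ref{generic} then gives a point of odd degree on the genus one curve $\Gamma_{\bar\lambda}$ over $\kappa'(c_1)$. This curve also has a divisor of degree $2$, so it has a rational point by Riemann--Roch. We obtain a $G$-equivariant map $E_{\bar\lambda_0}\to E_{\bar\lambda}$ over $\kappa'$, which is not constant because $G$ has no fixed point.

Every elliptic curve isogenous to $E_{\bar\lambda_0}$ has $j$-invariant in the algebraically closed field $\kappa$. But $j(E_{\bar\lambda})$ is the class of a sequence of distinct elements of $\kappa$, so it does not lie in $\kappa$. This is a contradiction.
\end{proof}

\section{Common splitting fields of Pfister forms}

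The construction of \S3 makes $Y$ much larger than $X$. To treat quadrics of equal dimension, we encode closed points in the splitting behaviour of Pfister forms. We first need surfaces whose points of odd degree all have large degree. The argument is an adaptation of Voisin's \cite{Voi25}, which builds on D. Mumford's \cite{Mum68}.

\begin{proposition}\label{K3}
For every odd $m$, there are an extension $\kappa_m/\kappa$ and a smooth complete intersection $S_m$ of three quadrics in $\PP^5_{\kappa_m}$ on which the least odd degree of a closed point is $m$.
\end{proposition}
\begin{proof}
Let $S$ be the generic intersection of three quadrics, over a rational function field $K$ over $\kappa$. Let $\kappa_m$ be the fixed field of the symmetric group in $K(S^m)$, and put $S_m=S_{\kappa_m}$. The first projection is a closed point of $S_m$ of degree $m$. Consider any closed point of odd degree $n$. It is separable, so it defines a symmetric cycle $\Gamma$ of codimension $2$ on $S^m\times S$ which is generically \'etale of degree $n$ over $S^m$.

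Let $\Gamma'\in\CH^2(S\times S)$ be the pull-back of $\Gamma$ along the diagonal $S\to S^m$. It has degree $n$ over the first factor. Over $K(S)$, the surface $S$ is the intersection of three generic quadrics through the generic point $x$ of $\PP^5_\kappa$. By Lemma \ref{generic}, the generic fibre of $\Gamma'$ is $b[x]+b'h^2$ for some integers $b,b'$. Since $b+8b'=n$, the integer $b$ is odd.

Now extend scalars to an algebraic closure of $K$. The surface $S$ has a nowhere vanishing $2$-form $\omega$, and $H^0(S,\Omega^1)=0$ (\cite{Del73}, Th\'eor\`eme 1.5). For every smooth variety $T$, the action of correspondences on Hodge cohomology gives a homomorphism
\[
\CH^2(T\times S)\to H^0(T,\Omega^2),\qquad \Theta\mapsto\Theta^*\omega .
\]
It commutes with pull-back along morphisms of smooth varieties, and sends the graph of a morphism $g$ to $g^*\omega$ (\cite{CR11}, \S1 and \S3).

By the K\"unneth formula and symmetry, $\Gamma^*\omega=\beta\sum_i\mathrm{pr}_i^*\omega$ for a scalar $\beta$. Pulling back to a dense open subset of the diagonal gives $m\beta\omega=b\omega$, because $h^2$ contributes only graphs of constant maps. So $\beta=1$, and $\Gamma^*\omega$ has rank $2m$. On an \'etale cover of a dense open subset of $S^m$, the cycle $\Gamma$ is a sum of $n$ graphs, so this rank is at most $2n$. Hence $n\geq m$.
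\end{proof}

Let $F$ be a dyadic field with $2$-independent units $a_1,\dots,a_n$. For $I\subset\{1,\dots,n\}$, put $a_I=\prod_{j\in I}a_j$. Let $V$ be the free $\OO$-module with basis $(e_I)$ and coordinates $(x_I)$, and write $x_j$ for $x_{\{j\}}$. It carries the Pfister form $\pi_0=\sum_I a_Ix_I^2$. Put
\[
\alpha_j=\sqrt{\bar a_j},\qquad E=\bar F(\alpha_1,\dots,\alpha_n).
\]
We identify $\bar V$ with $E$ by $\bar e_I\mapsto\alpha_I=\prod_{j\in I}\alpha_j$. Then $\bar\pi_0$ is the anisotropic quasi-Pfister form $u\mapsto u^2$. For any quadratic form $B$, we write $B(x,y)=B(x+y)-B(x)-B(y)$.

\begin{definition}
A \emph{deformation} of $\pi_0$ is a form $\pi=\pi_0+\eps B_\pi$ on $V$, with $B_\pi$ integral, such that:
\begin{enumerate}
\item $\pi$ is isometric over $F$ to a Pfister form.
\item The restriction of $B_\pi$ to the span of the $e_I$ with $|I|\leq1$ is a form $f_\pi(x_1,\dots,x_n)$ not involving $x_\emptyset$.
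\end{enumerate}
We write $\ell_\pi$ for the linear form $u\mapsto\bar B_\pi(1,u)$ on $E$.
\end{definition}

Every deformation has anisotropic reduction, and so satisfies \eqref{even}.

\begin{lemma}\label{exist}
\begin{enumerate}
\item For each $I$ with $|I|\geq3$, there is a deformation $\pi_I$ with $f_{\pi_I}=0$ and $\ell_{\pi_I}=x_I$.
\item Let $f$ be either $x_ix_j-x_l^2$, with $i,j,l$ distinct, or the square of a linear form in $x_1,\dots,x_n$ over $\OO$. Then there is a deformation $\pi$ with $f_\pi=f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $I=J\sqcup\{i,j\}$, and consider
\[
N=(u_0^2+\eps u_0u_3+a_Iu_3^2)+(a_iu_1^2+\eps u_1u_2+a_ja_Ju_2^2).
\]
The second summand is isometric to $a_i$ times the first, so $N$ is a $2$-fold Pfister form. Hence the orthogonal sum of the forms $a_HN$, over all $H$ disjoint from $\{i,j\}$, is a Pfister form. Put $H'=H\cup\{i\}$, and write $\triangle$ for symmetric difference. In the summand $a_HN$, substitute
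\[
u_0=x_H,\qquad u_1=x_{H'},\qquad u_2=x_{H'\triangle I}/a_{H\cap J},\qquad u_3=x_{H\triangle I}/a_{H\cap J}.
\]
Every coordinate of $V$ is used exactly once, and the sum becomes $\pi_0+\eps B$ with
\[
B=\sum_H a_{H\setminus J}\,(x_Hx_{H\triangle I}+x_{H'}x_{H'\triangle I}).
\]
The only term containing $x_\emptyset$ is $x_\emptyset x_I$. On the span of the basis vectors indexed by sets of size at most $1$, the form $B$ vanishes if $|I|\geq3$ and equals $x_ix_j$ if $I=\{i,j\}$. This proves (1). The first case of (2) follows by taking $I=\{i,j\}$ and replacing $a_l$ by $a_l-\eps$ in the construction.

If $f$ is a square, then $\psi=\sum_ja_jx_j^2+\eps f$ has a symmetric matrix congruent to $\mathrm{diag}(a_j)$ modulo $\eps$. Gram--Schmidt gives $\psi\simeq\form{b_1,\dots,b_n}$ with $b_j\equiv a_j \bmod\eps$. We may then take $\pi=x_\emptyset^2+\psi+\sum_{|I|\geq2}b_Ix_I^2$.
\end{proof}

To first order, the multiplicativity of Pfister forms becomes a Leibniz rule.

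\begin{lemma}\label{leibniz}
For every deformation $\pi$ and all $u,w\in E$,
\[
\bar B_\pi(uw)=u^2\bar B_\pi(w)+w^2\bar B_\pi(u)\qquad\text{and}\qquad \bar B_\pi(u,w)=\ell_\pi(uw).
\]
\end{lemma}
\begin{proof}
Write $B=B_\pi$, and lift $u,w$ to $x,y\in V$. There are vectors $z,z'$ with $\pi(z)=\pi(x)\pi(y)$ and $\pi_0(z')=\pi_0(x)\pi_0(y)$. They are integral by \eqref{even}, and $\bar z=uw$. We have
\[
\pi_0(z)-\pi_0(z')=\eps\bigl(\pi_0(x)B(y)+\pi_0(y)B(x)-B(z)+\eps B(x)B(y)\bigr),
\]
so Corollary \ref{keytwo} gives the first identity. Polarising it gives $\bar B(uw',uw)=u^2\bar B(w',w)$. For $u\neq0$, the second identity follows on putting $w'=u$ and cancelling the scalar $u^2\in\bar F$.
\end{proof}

\begin{proposition}\label{slots}
Let $\Pi$ be a finite set of deformations containing $\pi_0$ and all the $\pi_I$ with $|I|\geq3$.
\begin{enumerate}
\item If the forms $f_\pi$, $\pi\in\Pi$, have a common nontrivial zero over an extension of odd degree $m$, then $\Pi$ has a common splitting field of degree $2m$.
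\item If $\Pi$ has a common splitting field of finite degree not divisible by $4$, then the forms $\bar f_\pi$ have a common nontrivial zero over an extension of $E$ of odd degree.
\end{enumerate}
\end{proposition}
\begin{proof}
If $x$ is a common zero over $L$, then every $\pi_L$ contains $\form{1,b}$, where $b=\sum_ja_jx_j^2$. These forms are anisotropic, so $L(\sqrt{-b})$ is a quadratic extension of $L$ which splits them. This proves (1).

Let $M$ be a splitting field as in (2), and let $L$ be the fixed field of a Sylow $2$-subgroup in its Galois closure. The factors of $M\otimes_FL$ have $2$-power degree over $L$, so one of them has degree at most $2$. Replacing $F$ by $L$, we may assume that some $F(\sqrt{-b})$ splits $\Pi$.

For each $\pi$, choose $y_\pi$ orthogonal to $e_\emptyset$ with respect to $\pi$, such that $\pi(y_\pi)=b$. By \eqref{even}, we may take $b$ to be a unit, and then all $y_\pi$ are integral. Corollary \ref{keytwo} shows that they have a common reduction $\theta\neq0$, and that $\bar B_\pi(\theta)=0$. The orthogonality reads
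\[
2(y_\pi)_\emptyset+\eps B_\pi(e_\emptyset,y_\pi)=0 .
\]
Since $v(\eps)<v(2)$, it gives $\ell_\pi(\theta)=0$. For $\pi=\pi_0$, it gives $x_\emptyset(\theta)=0$, so $\theta\notin\bar F$. The vector
\[
\nabla\theta=(\partial\theta/\partial\alpha_1,\dots,\partial\theta/\partial\alpha_n)\in E^n
\]
is therefore nonzero. We claim that it is a zero of every $\bar f_\pi$.

Regard $A=E\otimes_{\bar F}E$ as an algebra over the first factor, and extend all forms from $E$ to $A$. The identities of Lemma \ref{leibniz} persist, since $\bar F$ is infinite. The maximal ideal $\mathfrak n$ of $A$ is generated by the elements $\eta_j=1\otimes\alpha_j-\alpha_j\otimes1$. They have square zero, and their square-free monomials form a basis of $A$. The span $A_2$ of the $1\otimes\alpha_I$ with $|I|\leq2$ is also spanned by the monomials of degree at most $2$ in the $\eta_j$, so $A=A_2\oplus\mathfrak n^3$. The forms $\ell_{\pi_I}$ are a basis of the annihilator of $A_2$. They therefore restrict to a basis of the dual of $\mathfrak n^3$.

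Given $\pi$, we can thus choose $\beta_I\in E$ such that, for $B=\bar B_\pi+\sum_I\beta_I\bar B_{\pi_I}$, the linear form $B(1,\cdot)$ vanishes on $\mathfrak n^3$. By Lemma \ref{leibniz}, $B$ vanishes on products of two elements of $\mathfrak n$, and its polar form vanishes on $\mathfrak n\times\mathfrak n^2$. Hence $B|_{\mathfrak n}$ factors through $\mathfrak n/\mathfrak n^2$.

Put $\zeta=1\otimes\theta-\theta\otimes1\in\mathfrak n$. We have $B(\zeta)=0$, because $B(1)$, $B(1\otimes\theta)$ and $B(1,1\otimes\theta)$ all vanish. Also $\zeta\equiv\sum_j(\partial\theta/\partial\alpha_j)\eta_j \bmod\mathfrak n^2$. Since $f_{\pi_I}=0$ for all $I$, the value of $B$ on this last sum is $\bar f_\pi(\nabla\theta)$. The claim follows.
\end{proof}

\begin{theorem}\label{pfister}
There is an integer $r<2^{21}$ with the following property. For each odd $m$, there are a dyadic field $F_m\supset k$ and a family $\Pi_m$ of $r$ deformations of dimension $2^{21}$, including $\pi_0$, such that:
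\begin{enumerate}
\item $\Pi_m$ has a common splitting field of degree $2m$.
\item Over the ultraproduct of the $F_m$, every finite common splitting field of the resulting family has degree divisible by $4$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $S_m$ from Proposition \ref{K3}. Let $K_m$ be a henselian valued extension of $k$ with residue field $\kappa_m$. Lift the equations of $S_m$ to integral forms $g_1,g_2,g_3$ in $w_0,\dots,w_5$. By Hensel's lemma, they have a common nontrivial zero $w$ over an extension of $K_m$ of degree $m$.

Take $n=21$ variables $y_{ij}=y_{ji}$, where $0\leq i,j\leq5$. Let $l_s$ be the linear form with $l_s(w_iw_j)=g_s$, and consider the eighteen forms
\begin{equation}\label{veronese}
y_{ii}y_{jj}-y_{ij}^2\quad(i<j),\qquad l_1^2,\quad l_2^2,\quad l_3^2 .
\end{equation}
They vanish at $(w_iw_j)$. In characteristic $2$, the first fifteen equations imply $y_{ij}=\sqrt{y_{ii}}\sqrt{y_{jj}}$. So, for any nontrivial zero of the reduction of \eqref{veronese}, a nonzero row of $(y_{ij})$ is a point of $S_m$ over the same field.

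Let $F_m=K_m(a_1,\dots,a_{21},\eps)$ as in Example \ref{dyadic}. Let $\Pi_m$ consist of $\pi_0$, the $\pi_I$, and one deformation from Lemma \ref{exist} for each form in \eqref{veronese}. Then $r=2^{21}-213$, and (1) follows from Proposition \ref{slots}.

The field $E_m=\kappa_m(\alpha_1,\dots,\alpha_{21})$ is purely transcendental over $\kappa_m$, so over it $S_m$ has no point of odd degree less than $m$. The existence of a point over a separable extension of a given degree is first-order. Hence the ultraproduct of the $S_m$ has no point of odd degree over the ultraproduct of the $E_m$. Part (2) of Proposition \ref{slots}, applied to the ultraproduct of the $F_m$, now gives (2).
\end{proof}

\section{Birational geometry of quadrics}

In this last section, we relate splitting fields of degree $\equiv2\bmod4$ to maps between quadrics of equal dimension. All fields have characteristic $0$. Given an anisotropic $2$-fold Pfister form $\nu$ and a nonzero nondegenerate form $\sigma$, we write
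\[
Z=X_{\nu\perp\sigma},\qquad Y_\gamma=X_{\gamma\nu'\perp\sigma},\qquad C=X_{\nu'} .
\]
If $\gamma\in D(\nu)$, then $Y_\gamma$ is a hyperplane section of $Z$.

\begin{proposition}\label{birational}
Suppose that $\nu$ and $\sigma$, defined over $F$, become hyperbolic over an extension of degree $\equiv2\bmod4$. Then $Y_\gamma$ is birational to $Y_1$ for all $\gamma\in D(\nu)$, and $Z$ is birational to $Y_1\times\PP^1$.
\end{proposition}
\begin{proof}
Let $M_1$ be the given extension, and let $M_2$ be a multiquadratic extension which splits both forms. Choose integers with $n_1[M_1:F]+n_2[M_2:F]=2$, and isotropic vectors $p_i$ of $\nu'$ over $M_i$. Pushing forward the corresponding points gives a divisor $z=n_1[p_1]+n_2[p_2]$ of degree $2$ on the conic $C$. It is linearly equivalent to a line section. Hence it is the divisor of a rational function $g$ on the cone over $C$ which is homogeneous of degree $1$.

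Let $\mathfrak b$ be the symmetric bilinear form with $\mathfrak b(x,x)=\nu'(x)$, and put
\[
R(x,y)=\prod_{i=1}^2N_{M_i/F}\bigl(\det(x,y,p_i)\bigr)^{n_i}.
\]
On $C\times C$, the form $\mathfrak b(x,y)$ has divisor $2\Delta$, where $\Delta$ is the diagonal. For a geometric point $p$ of $C$, the form $\det(x,y,p)$ has divisor $\Delta+p\times C+C\times p$. Comparing divisors, we find $\beta\in F^*$ such that
\begin{equation}\label{resultant}
R(x,y)=\beta\,\mathfrak b(x,y)\,g(x)g(y)
\end{equation}
on the product of two copies of the cone.

Let $e$ be a nonzero vector of $\nu'$, and let $w_1,w_2$ be a basis of $e^\perp$. Put $K=F(\xi)$ and $w=w_1+\xi w_2$. Projection to the line $\PP(e^\perp)$ shows that, for any $\gamma\in F^*$, the field $F(Y_\gamma)$ is the function field of the form
\[
\gamma\tau\perp\sigma\ \text{ over }K,\qquad\text{where }\tau=\form{\nu'(e),\nu'(w)}.
\]
Let $K'=K(s)$ with $s^2=-\nu'(w)/\nu'(e)$. The vectors $x=w+se$ and $y=w-se$ give conjugate generic points of $C$. For them, $R(x,y)=4s^2R(w,e)$ and $\mathfrak b(x,y)=-2s^2\nu'(e)$. So \eqref{resultant} becomes
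\[
\gamma_e:=-2\beta\,\nu'(e)=\frac{4R(w,e)}{N_{K'/K}(g(x))}.
\]
The numerator is a square times a product of norms from the fields $M_i(\xi)$, so it is a similarity factor of $\sigma_K$. The denominator is a similarity factor of $\tau$. Thus $\gamma_e\gamma\tau\perp\sigma$ is similar to $\gamma\tau\perp\sigma$, and $Y_{\gamma_e\gamma}$ is birational to $Y_\gamma$ for every $\gamma\in F^*$.

The constant $\beta$ does not depend on $e$. It follows that $Y_\gamma$ is birational to $Y_1$ whenever $\gamma=\gamma_e/\gamma_{e'}=\nu'(e)/\nu'(e')$. Every $\gamma\in D(\nu)$ has this form, because $\nu'$ and $\gamma\nu'$ embed as hyperplanes in $\nu$ and so have a nonzero value in common.

Finally, write $\nu=\form{1,a,b,ab}$, and project $Z$ to $\PP^1$ by the first two coordinates. The generic fibre is the quadric of $\form{\gamma,b,ab}\perp\sigma$ over $F(\xi)$, where $\gamma=1+a\xi^2$. Since $\form{\gamma,b,ab}\simeq a\gamma\nu'$, the first assertion shows that this fibre is birational to $Y_1$ over $F(\xi)$.
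\end{proof}

For the converse, we use a fixed point argument.

\begin{proposition}\label{fixed}
Let $\nu,\pi_1,\dots,\pi_r$ be anisotropic Pfister forms over $F$, with $\dim\nu=4$ and $r\geq1$, and let $\gamma\in F^*$. Suppose that $\mathcal F$ specialises to $F$ by a valuation for which $t_1,\dots,t_r$ are independent. Put $\sigma=t_1\pi_1\perp\dots\perp t_r\pi_r$. If there is a rational map $Y_\gamma\rat Y_1$ over $\mathcal F$, then at least one of the following holds:
\begin{enumerate}
\item $\nu,\pi_1,\dots,\pi_r$ have a common splitting field of degree $\equiv2\bmod4$ over $F$.
\item $\gamma\in D(\pi_s)$ for all $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $x=(1,x_1,x_2)$ be the generic point of $\PP^2$, and put $u=\gamma\nu'(x)$. Take variables $c_1,\dots,c_r$, and put $c_0=-c_1-\dots-c_r$. Adjoin to $\mathcal F(x,c)$ the square roots of the elements $uc_0c_st_s$, for $s\geq1$. Over the resulting field, $\gamma\nu'\perp\sigma$ contains the isotropic form
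\[
\form{u,t_1,\dots,t_r}\simeq uc_0\form{c_0,\dots,c_r}.
\]
So $\nu'\perp\sigma$ is isotropic there as well. It is similar to $c_0u\nu'\perp c_1\pi_1\perp\dots\perp c_r\pi_r$, which is the form
\[
\sum_{s=1}^r c_s\bigl(\pi_s(z_s)-u\nu'(y)\bigr).
\]
By Lemma \ref{ramify}, this form is isotropic over $F(x,c)$. By Lemma \ref{generic}, the $r$ bracketed forms have a common nontrivial zero over an extension $K/F(x)$ of odd degree. As $\nu'$ and the $\pi_s$ are anisotropic over $K$, we obtain $y\in K^3$ such that
\[
g=\gamma\,\nu'(x)\nu'(y)\in D((\pi_s)_K)\quad\text{for all }s .
\]

Let $T$ be a smooth projective integral surface over $F$ with function field $K$, on which $x$ and $y$ define morphisms to $\PP^2$. Let $H_1,H_2$ be the pull-backs of a line. Let $D$ be the sum of the two pull-backs of $C$, so that $D\sim2H_1+2H_2$. Intersection numbers will be degrees over $F$.

Assume that (1) fails. Then all finite common splitting fields have degree divisible by $4$. Every component of $D$ maps to the anisotropic conic $C$, so its closed points have even degree. Along a component of odd multiplicity, $g$ has odd order, so every $\pi_s$ is isotropic over the function field of that component. The closed points of its normalisation therefore have degree divisible by $4$. It follows that $D\cdot H_i\equiv0\bmod4$ for $i=1,2$, which means that
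\[
H_1^2\equiv H_1\cdot H_2\equiv H_2^2 \pmod 2.
\]
Now $H_1^2=[K:F(x)]$ is odd. The pull-back of the diagonal under $(x,y)\colon T\to\PP^2\times\PP^2$ thus has odd degree $H_1^2+H_1\cdot H_2+H_2^2$. It is represented by a zero-cycle on the locus $x=y$, so this locus contains a closed point $P$ of odd degree.

The image of $P$ does not lie on $C$. After rescaling the vectors $x$ and $y$, which changes $g$ by a square, $g$ is a unit at $P$ whose value is $\gamma$ times a square. Since $P$ is a regular point, $K$ has a valuation centred at $P$ with residue field $F(P)$. Hence each $\pi_s\perp\form{-\gamma}$ is isotropic over $F(P)$, and so over $F$. This is (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
The quadric $Z$ is anisotropic, because the $t_s$ are independent for the monomial valuation. Proposition \ref{birational} shows that (3) implies (2). An anisotropic quadric with $\ione=1$ is not ruled (\cite{Tot08}, Corollary 3.2), so (2) implies (1).

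Assume (1). Then $Z$ maps rationally to its hyperplane section $Y_1$. Let $\gamma$ be the generic value of $\nu$, over a rational function field $F'$ in four variables over $F$. There is a rational map $Y_\gamma\rat Y_1$ over $F'(t_1,\dots,t_r)$, and we apply Proposition \ref{fixed}. In its first case, (3) follows by specialising $F'$ to $F$. In its second case, $\nu$ is a subform of every $\pi_s$ by the Cassels--Pfister subform theorem, and any quadratic splitting field of $\nu$ gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Take $F_m$ and $\Pi_m$ from Theorem \ref{pfister}, with a common splitting field $M_m$ of degree $2m$. We first adjoin a $2$-fold Pfister form which is split by $M_m$. Over $F_m(a,b)$, with $a$ and $b$ variables, let $W$ be the Weil restriction from $M_m(a,b)$ of the conic of $\form{1,a,b}$. Let $F_m'$ be the function field of $W$, and put $\nu=\form{1,a,b,ab}$. The field $M_m\otimes_{F_m}F_m'$ splits $\nu$ and $\Pi_m$.

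The form $\nu$ is anisotropic over $F_m'$. Indeed, $W$ is a form of $(\PP^1)^{2m}$ whose factors are permuted transitively by the Galois group. The invariant part of its geometric Picard group is therefore generated by $\OO(1,\dots,1)$. This class comes from a line bundle on $W$, since taking norms maps $W$ to the projective space $|\OO(m)|$ of effective divisors of degree $2m$ on the plane conic. By the Hochschild--Serre sequence, the Brauer group of $F_m(a,b)$ injects into that of $F_m'$.

The variety $W$ extends to a smooth family over the locus $ab\neq0$, and this family has an $F_m$-point above $(a,b)=(\eps,-1)$. So $F_m'$ specialises to $F_m$, in such a way that $a$ has residue $\eps$. In particular, the members of $\Pi_m$ stay anisotropic over $F_m'$.

Let $\pi_1,\dots,\pi_n$ be the members of $\Pi_m$, followed by as many copies of $\nu$ as are needed to make the total dimension $d-1$. Over $\mathcal F_m=F_m'(t_1,\dots,t_n)$, put $\sigma=t_1\pi_1\perp\dots\perp t_n\pi_n$. The quadrics $Y_a$ and $Y_1$ over $\mathcal F_m$ are anisotropic of dimension $d$. By Proposition \ref{birational}, they are birational, and $Z$ is ruled.

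Now let $F\subset F'\subset\mathcal F$ be the ultraproducts. Then $F'$ specialises to $F$, and $\mathcal F$ specialises to $F'$ with the $t_s$ independent. The forms $\nu$ and $\pi_s$ are anisotropic over $F'$. By Theorem \ref{pfister} and specialisation, they have no common splitting field of degree $\equiv2\bmod4$ over $F'$. Moreover, $\pi_0$ does not represent $a$ over $F'$, since by \eqref{even} it does not represent $\eps$ over $F$. Proposition \ref{fixed} shows that there is no rational map $Y_a\rat Y_1$ over $\mathcal F$.

By Lemma \ref{ultra}, we have $\delta(Y_a,Y_1)>N$ over some $\mathcal F_m$. The two quadrics and a birational map between them are defined over a finitely generated extension of $k$ inside $\mathcal F_m$, and passing to a subfield cannot decrease $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{logic}]
Suppose that a first-order condition, valid over some extension of odd degree, characterised the property in (1). It would hold for the pairs of Theorem \ref{mainA} over suitable fields $L_m$, and hence over their ultraproduct. This contradicts Lemma \ref{ultra}. The same argument with $L_m=F$ shows that the property is not first-order.

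In the proof of Theorem \ref{mainB}, the quadrics $Y_a$ and $Y_1$ are birational over each $\mathcal F_m$. Over $\mathcal F$ there is no rational map $Y_a\rat Y_1$, so they are not even stably birational. This proves (2). The quadric $Z$ is ruled over each $\mathcal F_m$, and so has $\ione>1$ there. If $\ione(Z)>1$ held over $\mathcal F$, there would be a rational map $Z\rat Y_1$, and hence one from $Y_a$ to $Y_1$. So $\ione(Z)=1$ over $\mathcal F$, and $Z$ is not ruled over $\mathcal F$. This proves (3).
\end{proof}

\begin{thebibliography}{EKM08}

\bibitem[AO95]{AO95}
H.~Ahmad and J.~Ohm.
\newblock Function fields of Pfister neighbors.
\newblock {\em J. Algebra}, 178:653--664, 1995.

\bibitem[CR11]{CR11}
A.~Chatzistamatiou and K.~R\"ulling.
\newblock Higher direct images of the structure sheaf in positive characteristic.
\newblock {\em Algebra Number Theory}, 5:693--775, 2011.

\bibitem[CTL10]{CTL10}
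J.-L. Colliot-Th\'el\`ene and M.~Levine.
\newblock Une version du th\'eor\`eme d'Amer et Brumer pour les z\'ero-cycles.
\newblock In {\em Quadratic forms, linear algebraic groups, and cohomology}. Springer, 2010.

\bibitem[Del73]{Del73}
P.~Deligne.
\newblock Cohomologie des intersections compl\`etes.
\newblock In {\em SGA 7 II}, Expos\'e XI, Lecture Notes in Math. 340. Springer, 1973.

\bibitem[EKM08]{EKM08}
R.~Elman, N.~Karpenko, and A.~Merkurjev.
\newblock {\em The algebraic and geometric theory of quadratic forms}.
\newblock Amer. Math. Soc., 2008.

\bibitem[Hof95]{Hof95}
D.W. Hoffmann.
\newblock Isotropy of quadratic forms over the function field of a quadric.
\newblock {\em Math. Z.}, 220:461--476, 1995.

\bibitem[Hof04]{Hof04}
D.W. Hoffmann.
\newblock Diagonal forms of degree $p$ in characteristic $p$.
\newblock {\em Contemp. Math.}, 344:135--183, 2004.

\bibitem[HPT18]{HPT18}
B.~Hassett, A.~Pirutka, and Y.~Tschinkel.
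\newblock Stable rationality of quadric surface bundles over surfaces.
\newblock {\em Acta Math.}, 220:341--365, 2018.

\bibitem[Izh04]{Izh04}
O.T. Izhboldin.
\newblock Some new results concerning isotropy of low-dimensional forms.
\newblock In {\em Geometric methods in the algebraic theory of quadratic forms}, Lecture Notes in Math. 1835. Springer, 2004.

\bibitem[Kar04]{Kar04}
N.A. Karpenko.
\newblock Izhboldin's results on stably birational equivalence of quadrics.
\newblock In {\em Geometric methods in the algebraic theory of quadratic forms}, Lecture Notes in Math. 1835. Springer, 2004.

\bibitem[KM03]{KM03}
N.~Karpenko and A.~Merkurjev.
\newblock Essential dimension of quadrics.
\newblock {\em Invent. Math.}, 153:361--372, 2003.

\bibitem[Mum68]{Mum68}
D.~Mumford.
\newblock Rational equivalence of $0$-cycles on surfaces.
\newblock {\em J. Math. Kyoto Univ.}, 9:195--204, 1968.

\bibitem[Pre87]{Pre87}
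A.~Prestel.
\newblock On the size of zeros of quadratic forms over rational function fields.
\newblock {\em J. Reine Angew. Math.}, 378:101--112, 1987.

\bibitem[Ros90]{Ros90}
M.~Rost.
\newblock On quadratic forms isotropic over the function field of a conic.
\newblock {\em Math. Ann.}, 288:511--513, 1990.

\bibitem[Scu13]{Scu13}
S.~Scully.
\newblock Rational maps between quasilinear hypersurfaces.
\newblock {\em Compos. Math.}, 149:333--355, 2013.
\newblock Numbering as in the 2011 preprint arXiv:1111.3869.

\bibitem[Tot07]{Tot07}
B.~Totaro.
\newblock The automorphism group of an affine quadric.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 143:1--8, 2007.

\bibitem[Tot08]{Tot08}
B.~Totaro.
\newblock Birational geometry of quadrics in characteristic 2.
\newblock {\em J. Algebraic Geom.}, 17:577--597, 2008.

\bibitem[Tot09]{Tot09}
B.~Totaro.
\newblock Birational geometry of quadrics.
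\newblock {\em Bull. Soc. Math. France}, 137:253--276, 2009.

\bibitem[Voi25]{Voi25}
C.~Voisin.
\newblock Unboundedness of zero-cycles on higher dimensional Fano manifolds.
\newblock Preprint, arXiv:2511.23080, 2025.

\end{thebibliography}

\end{document}
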